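\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\cj}[2]{{}^{#1}#2}
\DeclareMathOperator{\re}{Re}

\title[Factorization into linearizable automorphisms]{Factorization of volume-preserving and symplectic holomorphic automorphisms into linearizable ones}
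\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every volume-preserving holomorphic automorphism of $\C^n$, $n\ge 2$, is a composition of $48$ homotheties, each written in its own volume-preserving global coordinates. The same holds for symplectic automorphisms and symplectic coordinates. This settles the holomorphic version of a conjecture of Maubach and Poloni: the group of automorphisms with constant Jacobian, which is the closure of the polynomial automorphism group, is generated by its linearizable elements. We also show that the commutator subgroups of this group and of the conformally symplectic group are the volume-preserving and the symplectic group, and that $16$ commutators always suffice. The bounds do not depend on $n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question about a group of transformations is whether its elements are finite compositions of transformations of a simple kind. For matrices over a field this is answered by Gaussian elimination, and for polynomial automorphisms of the plane by the theorem of Jung. For special linear and symplectic matrices with holomorphic entries it is the Gromov--Vaserstein problem, solved in \cite{IK} and \cite{Scho}. Here we consider the question for nonlinear holomorphic maps.

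Let $n\ge 2$, and let $\omega$ be one of the forms
\[
dz_1\wedge\dots\wedge dz_n \qquad\text{or, for even $n$,}\qquad dz_1\wedge dz_2+\dots+dz_{n-1}\wedge dz_n .
\]
We work with the following two groups of holomorphic automorphisms:
\[
G=\{F\in\Aut(\C^n): F^*\omega=\omega\},\qquad \widehat G=\{F\in\Aut(\C^n): F^*\omega\in\C^*\omega\}.
\]
With the compact-open topology they are Polish groups. The most familiar elements of $G$ are the shears $z\mapsto z+f(z)v$ preserving $\omega$, where $f$ is an entire function that is constant in the direction $v$. The following theorem is due to Anders\'en \cite{And} for the volume form and to Forstneri\v c \cite{For96} for the symplectic form.

\begin{theo}\label{old}
The polynomial shears in $G$ generate a dense subgroup of $G$.
\end{theo}

Density cannot be improved to equality. By \cite{And} and \cite{AL}, there are volume-preserving automorphisms in every dimension $n\ge2$ which are not finite compositions of shears, even transcendental ones. An exact factorization therefore needs a larger supply of factors.

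For polynomial automorphisms, where shears and linear maps fail to generate in dimension three \cite{SU}, such a supply was proposed by Maubach and Poloni \cite{MP}. They showed that the Nagata automorphism becomes \textbf{linearizable}, that is, conjugate to a linear map, after composition with a suitable diagonal map. They conjectured that the linearizable polynomial automorphisms generate all polynomial automorphisms.

By Theorem \ref{old}, the closure of the polynomial automorphism group in $\Aut(\C^n)$ is the group $\widehat G$ of the volume form. Our main theorem proves the conjectured statement for this closure and for its symplectic counterpart, with a uniform bound on the number of factors. Throughout the paper we fix a real number $0<\lambda<1$ and write $\Lambda(z)=\lambda z$.

\begin{theo}\label{main}
For every $F\in G$ there exist $g_1,\dots,g_{48}\in G$ such that
\[
F=(g_1\Lambda g_1^{-1})(g_2\Lambda^{-1}g_2^{-1})\cdots(g_{47}\Lambda g_{47}^{-1})(g_{48}\Lambda^{-1}g_{48}^{-1}).
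\]
Every element of $\widehat G$ is a product of $49$ automorphisms, each conjugate by an element of $G$ to a scalar multiple of the identity.
\end{theo}

To our knowledge, even the existence of a finite factorization of this kind was not known in any dimension. The number of factors depends neither on $n$ nor on $\lambda$, so the factors can be required to multiply $\omega$ by constants arbitrarily close to $1$. The proof also gives factorizations into commutators and into flows.

\begin{theo}\label{main2}
The commutator subgroup of $\widehat G$ is $G$, and every element of $G$ is a product of $16$ commutators in $\widehat G$. Every element of $\widehat G$ is a composition of $33$ time-one maps of complete holomorphic vector fields $X$ with $L_X\omega\in\C\omega$.
\end{theo}

Our factors are holomorphic even when $F$ is polynomial, and we make no claim about the polynomial conjecture itself. In fact a uniform bound is impossible with polynomial factors, as one deduces easily from \cite{MO} and \cite{BF}.

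\begin{prop}\label{poly}
For every $N$ there is a polynomial automorphism of $\C^2$ with Jacobian one which is not a product of $N$ polynomially linearizable automorphisms.
\end{prop}

\subsection{Strategy of the proof}
We consider words of a fixed length whose letters are conjugates of $\Lambda$, of $\Lambda^{-1}$, or of a translation, and we let $\pi$ be the map that multiplies out a word. We show that the image of $\pi$ is comeager in $G$. Every element of $G$ is then a product of two values of $\pi$.

The analytic step concerns one special word, made of cancelling pairs $(x,x^{-1})$. The values of $\pi$ on any neighbourhood of this word are dense in a neighbourhood of the identity (Proposition \ref{local}). To see this we split an automorphism into two factors, each approximating a map tangent to the identity along a long segment. The pairs are then used to rescale such a factor and to move the origin to the far end of the segment, where a single commutator does the job.

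This rests on a telescoping identity, which says that $EP$ is conjugate to $E_kP$, with $E_k$ a conjugate of $E$ by a power of $P$. It is the computation behind linearization at an attracting fixed point \cite{RR}, and it is related to the commutator tricks for diffeomorphism groups in \cite{BIP}. Making a map diagonalizable by multiplying it with a diagonal one is the device of \cite{MP}; for unitriangular holomorphic matrices it appears in \cite[Section 5]{HKT}.

The analytic step cannot simply be iterated, because the pairs no longer cancel once they have been used. The second step shows that they can be restored. If a word has one cancelling pair of conjugates of a translation, then an arbitrarily small perturbation of it is Hurwitz equivalent to a word containing the special word (Proposition \ref{restore}). Baire's theorem then finishes the proof.

\section{The Anders\'en--Lempert theorem and other tools}\label{tools}

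We write $B_r$ for the closed ball of radius $r$ about the origin, $\|\cdot\|_K$ for the supremum norm on $K$, and $z=(z_1,z')$. We put $\tau_c(z)=z+ce_1$, $\tau=\tau_1$ and $\cj{g}{x}=gxg^{-1}$.

Let $q$ be the degree of $\omega$. Contraction with $\omega$ identifies vector fields with $(q-1)$-forms. Thus a holomorphic $(q-2)$-form $\alpha$ defines a vector field $X(\alpha)$ by $\iota_{X(\alpha)}\omega=d\alpha$, and this field preserves $\omega$. We call $\alpha$ a potential of $X(\alpha)$. By the radial homotopy formula, every entire field $Y$ preserving $\omega$ has an entire potential $\alpha$, which depends holomorphically on any parameters and satisfies
\begin{equation}\label{pot}
\|\alpha\|_{B_r}\le C(n,r)\,\|Y\|_{B_r}.
\end{equation}

\begin{defi}
An \textbf{entire path} is a family $F_t\in G$, $t\in\C$, such that $F_0=\id$ and $F_t(z)$ is holomorphic in $(t,z)$. Its velocity field is $(\partial_tF_t)\circ F_t^{-1}$.
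\end{defi}

\begin{lemm}\label{path}
Every $E\in G$ is the endpoint $E_1$ of an entire path. Given $r,\eta>0$, for all $E$ in a neighbourhood of the identity the path can be chosen with $|\partial_tE_t|<\eta$ on $[0,1]\times B_r$.
\end{lemm}

\begin{proof}
Write $E=b+L\circ H$, where $L$ is linear, $H(0)=0$ and $DH(0)=I$. The linear maps in $G$ form a connected complex Lie group, so $L=e^{M_1}\cdots e^{M_k}$ with $M_i$ in its Lie algebra. Put
\[
E_t(z)=tb+e^{tM_1}\cdots e^{tM_k}\bigl(t^{-1}H(tz)\bigr),
\]
which extends holomorphically to $t=0$. For $E$ near the identity take $k=1$ and $M_1=\log L$. Then $E_t(z)\to z$ locally uniformly on $\C^{1+n}$ as $E\to\id$.
\end{proof}

We need the following form of the approximation theorem of \cite{And,AL,FR,For96}. We recall the usual proof, since we also want to approximate the time derivative.

\begin{theo}\label{AL}
Let $Z\subset[0,1]\times\C^n$ be compact and polynomially convex in $\C^{1+n}$. Let $\alpha_t$ be a $(q-2)$-form in $z$ with coefficients holomorphic in $(t,z)$ near $Z$, and let $\Phi_t$ be the flow of $X(\alpha_t)$, with $\Phi_0=\id$. Let $K$ be a compact set such that $(t,\Phi_t(z))$ is defined and lies in $Z$ for all $z\in K$ and $t\in[0,1]$. Then there is a compact neighbourhood $K'$ of $K$ such that $\Phi_t(z)$ is a limit of entire paths in the $C^1$-norm on $[0,1]\times K'$.
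\end{theo}

\begin{proof}
Choose a polynomially convex compact neighbourhood of $Z$ near which $\alpha_t$ is holomorphic, and choose $K'$ so that its trajectories stay in the interior of this neighbourhood. By the Oka--Weil theorem we may assume that $\alpha_t$ is polynomial in $(t,z)$.

A polynomial field preserving $\omega$ is a finite sum of complete fields preserving $\omega$. For the volume form this is Anders\'en's lemma \cite{And}. In the symplectic case one writes the Hamiltonian as a linear combination of powers of linear forms \cite{For96}. Hence $X(\alpha_t)=\sum_{j=1}^m a_j(t)V_j$, where the $a_j$ are polynomials and $V_j$ has a complete flow $\phi^j$ in $G$. Set $S(s,\epsilon)=\phi^1_{\epsilon a_1(s)}\circ\dots\circ\phi^m_{\epsilon a_m(s)}$. By the convergence of Euler's method, the entire paths
\[
S\bigl(\tfrac{N-1}{N}t,\tfrac tN\bigr)\circ\dots\circ S\bigl(\tfrac tN,\tfrac tN\bigr)\circ S\bigl(0,\tfrac tN\bigr)
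\]
converge to $\Phi_t$ as $N\to\infty$, uniformly on a neighbourhood of $[0,1]\times K'$ in $\C^{1+n}$. The Cauchy estimates give convergence in $C^1$.
\end{proof}

\begin{coro}\label{far}
Let $E_t$ be an entire path and $K$ a compact set. There is $c>0$ such that for every compact set $D\subset\{|\re z_1|\ge c\}$ there are entire paths arbitrarily $C^1$-close to $E_t$ on $[0,1]\times K$ and to the identity on $[0,1]\times D$.
\end{coro}

\begin{proof}
Choose $c>1$ with $|\re z_1|\le c-1$ on $E_t(K)$ for $t\in[0,1]$. Let $Z$ be the product of $[0,1]$, a union of three disjoint rectangles in the $z_1$-plane, and a large polydisc, where the middle part contains all $E_t(K)$ and the outer parts contain $D$. Apply Theorem \ref{AL}, taking for $\alpha_t$ a potential of the velocity field of $E_t$ near the middle part and $0$ near the outer parts.
\end{proof}

\begin{coro}\label{mix}
\textup{(a)} For $F\in G$ there are $a_k\in G$ with $a_k\to F$ and $\tau^{\pm k}a_k\tau^{\mp k}\to\id$ as $k\to\infty$.

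\textup{(b)} For $F,F'\in G$ there are $h_k\in G$ with $h_k\to F$ and $\tau^kh_k\tau^{-k}\to F'$.
\end{coro}

\begin{proof}
For fixed $j$ and all large $k$, Lemma \ref{path} and Corollary \ref{far} apply with $K=B_j$ and $D=\tau^k(B_j)\cup\tau^{-k}(B_j)$. Letting $j$ grow slowly with $k$ gives (a). For (b), take such sequences $a_k$ for $F$ and $a_k'$ for $F'$, and put $h_k=a_k\tau^{-k}a_k'\tau^k$.
\end{proof}

Finally we state two classical results. The first is due to Stolzenberg \cite{Sto}. The second combines the Oka--Weil theorem with Cartan's Theorems A and B; see \cite[Chapter 2]{For17}.

\begin{theo}\label{stolz}
Let $K\subset\C^n$ be compact and polynomially convex, and let $\gamma$ be a finite union of compact smooth arcs. If $\check H^1(K\cup\gamma,\mathbb Z)=0$, then $K\cup\gamma$ is polynomially convex.
\end{theo}

\begin{theo}\label{OW}
Let $O$ be a Stein manifold, $A\subset O$ a closed analytic subset, $a\in\mathcal O(A)$, and $L\subset O$ a compact $\mathcal O(O)$-convex set. A function which is holomorphic near $L$ and agrees there with $a$ on $A$ is a uniform limit on $L$ of functions $u\in\mathcal O(O)$ with $u|_A=a$.
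\end{theo}

\section{Proof of the main theorem}\label{sec-main}

Let $\cT$, $\cH^+$ and $\cH^-$ be the sets of conjugates of $\tau$, $\Lambda$ and $\Lambda^{-1}$ by elements of $G$. The linear maps in $G$ act transitively on $\C^n\setminus\{0\}$, so $\cT$ contains all nontrivial translations. In this section we prove the following more precise statement. Theorems \ref{main} and \ref{main2} are read off from it in Section \ref{sec-count}.

\begin{theo}\label{precise}
Every element of $G$ is a product of $16$ elements of $\cT$, $8$ elements of $\cH^+$ and $8$ elements of $\cH^-$. The order in which the three classes occur can be prescribed.
\end{theo}

The group $\Gamma$ generated by $G$ and $\Lambda$ is Polish, and $G$ is an open normal subgroup of it. The sets $\cT,\cH^+,\cH^-$ are conjugacy classes of $\Gamma$. We give each of them its topology as the quotient of $\Gamma$ by a centralizer, and let $\cL$ be their disjoint union. This is a Polish space \cite[Theorem 2.2.10]{Gao}. Conjugation $\Gamma\times\cL\to\cL$ and the inclusion $\cL\to\Gamma$ are continuous. Inversion is an equivariant bijection between homogeneous spaces, hence a homeomorphism of $\cL$. For $x\in\cL$, the continuous map $g\mapsto\cj{g}{x}$ sends $G$ onto the class of $x$, so it sends dense sets to dense sets.

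\begin{defi}
A \textbf{word} is an element $\bw=(x_1,\dots,x_m)$ of $\cL^m$, and $\pi(\bw)=x_1\cdots x_m$ is its product. A \textbf{pair} in a word consists of two consecutive letters of the form $\bp(x)=(x,x^{-1})$. Two words are \textbf{equivalent}, written $\bw\sim\bw'$, if they are related by a sequence of Hurwitz moves
\[
(x,y)\mapsto(xyx^{-1},x),\qquad (x,y)\mapsto(y,y^{-1}xy)
\]
on consecutive letters.
\end{defi}

The two moves are inverse to each other. Every sequence of moves is therefore a homeomorphism of $\cL^m$, and it preserves $\pi$. The moves allow us to put the classes of the letters in any order.

Consider the involution
\[
\sigma(z)=(-z_1,\,1-z_2,\,z_3,\dots,z_n),
\]
which is a Euclidean isometry and belongs to $G$. Define the words
\[
\bv=(\Lambda^{-1},\Lambda,\tau^{-1},\tau,\Lambda^{-1},\Lambda),\qquad \bw_0=(\bv,\cj{\sigma}{\bv}),
\]
where conjugation is applied letter by letter. We postpone the proof of the next result to Section \ref{sec-local}.

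\begin{prop}\label{local}
For every neighbourhood $\cN$ of $\bw_0$ in $\cL^{12}$, the closure of $\pi(\cN)$ contains a neighbourhood of the identity in $G$.
\end{prop}

\begin{lemm}\label{dense}
\textup{(a)} For $y,y'\in\cT$ there are $y_k\in\cT$ with $y_k\to y$ and $\tau^ky_k\tau^{-k}\to y'$.

\textup{(b)} The products of two elements of $\cT$ are dense in $G$.

\textup{(c)} For every $x\in\cT$, the set of $y\in\cT$ such that $x$ and $y$ generate a dense subgroup of $G$ is dense in $\cT$.
\end{lemm}

\begin{proof}
(a) Write $y=\cj{F}{\tau}$ and $y'=\cj{F'}{\tau}$, and take $y_k=\cj{h_k}{\tau}$ with $h_k$ from Corollary \ref{mix}(b). Then $\tau^ky_k\tau^{-k}$ is the conjugate of $\tau$ by $\tau^kh_k\tau^{-k}$.

(b) With $a_k$ as in Corollary \ref{mix}(a), we have $(a_k\tau^ka_k^{-1})\tau^{-k}=a_k(\tau^ka_k\tau^{-k})^{-1}\to F$.

(c) We may assume $x=\tau$. By (a), the set $\bigcup_k\tau^{-k}U\tau^k$ is open and dense for every nonempty open $U\subset\cT$. By Baire's theorem, for a dense set of $y$ the conjugates $\tau^ky\tau^{-k}$ are dense in $\cT$. The closed subgroup of $G$ generated by $\tau$ and such a $y$ contains $\cT$, so it equals $G$ by (b).
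\end{proof}

The manipulation of pairs in the next proof is familiar from the theory of Hurwitz spaces; compare the appendix of \cite{FV}.

\begin{lemm}\label{pairs}
\textup{(a)} Moving a pair to another position in a word gives an equivalent word.

\textup{(b)} Mark some disjoint pairs in a word $\bw$, and suppose that two of the unmarked letters generate a dense subgroup of $G$. Let $\bw'$ arise from $\bw$ by replacing each marked pair $\bp(x)$ by a pair $\bp(x')$, with $x'$ in the class of $x$. Then every neighbourhood of $\bw$ contains a word equivalent to $\bw'$.
\end{lemm}

\begin{proof}
Two moves of the first kind give each of the equivalences
\[
(\bp(x),y)\sim(y,\bp(x))\sim(\bp(\cj{y}{x}),y).
\]
The first one proves (a). Together they show that a pair can be conjugated by any other letter or its inverse, while all remaining letters are kept. So a marked pair can be conjugated by any element of the dense subgroup. The conjugates of $x'$ under this subgroup come arbitrarily close to $x$, which proves (b).
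\end{proof}

Let $\cW\subset\cL^{16}$ be the open and closed set of words with $8$ letters in $\cT$, $4$ letters in $\cH^+$ and $4$ letters in $\cH^-$. Note that $\pi(\cW)\subset G$. Let $S(i,j)$ be the set of words in $\cW$ equivalent to a word containing $i+j$ disjoint pairs, of which $i$ have letters in $\cT$ and $j$ have letters in $\cH^\pm$. These sets and their closures are invariant under the moves. We put
\[
\cX=\overline{S(1,0)} .
\]

\begin{prop}\label{restore}
The words equivalent to a word of the form $(a,b,\bp(\tau),\bw_0)$, with $a,b\in\cT$, are dense in $\cX$.
\end{prop}

\begin{proof}
Step 1: $S(1,j)\subset\overline{S(3,j)}$. Up to equivalence, a word in $S(1,j)$ has the form
\[
\bw=(x_3,x_2,x_1,\bp(v),y_1,y_2,y_3,\br),
\]
where $x_i,y_i,v\in\cT$ and $\br$ consists of the eight letters from $\cH^\pm$, with $j$ pairs among them. Let $U$ be an open neighbourhood of $\bw$. By Lemma \ref{dense}(a), there are a power $u=\tau^k$ with $k\geq1$ and letters $\tilde y_i$ close to $y_i$ such that $\tilde x_i=u\tilde y_i^{-1}u^{-1}$ is close to $x_i$. We choose them so that
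\[
(\tilde x_3,\tilde x_2,\tilde x_1,\bp(v),\tilde y_1,\tilde y_2,\tilde y_3,\br)\in U.
\]
For fixed $u$ this is an open condition on $(\tilde y_1,\tilde y_2,\tilde y_3)$. By Lemma \ref{dense}(c) we may thus assume that $\tilde y_1$ and $\tilde y_2$ generate a dense subgroup. By Lemma \ref{pairs}(b), $U$ contains a word equivalent to
\[
(\tilde x_3,\tilde x_2,\tilde x_1,u,u^{-1},\tilde y_1,\tilde y_2,\tilde y_3,\br).
\]
Moves of the second kind bring $u$ to the front and the $\tilde y_i$ in front of $u^{-1}$. The result is
\[
(u,\tilde y_3^{-1},\tilde y_2^{-1},\tilde y_1^{-1},\tilde y_1,\tilde y_2,\tilde y_3,u',\br)
\]
for some $u'\in\cT$. Extracting the three nested pairs one after the other with Lemma \ref{pairs}(a), we see that this word is in $S(3,j)$.

Step 2: $S(3,j)\subset\overline{S(1,j+1)}$ for $j<4$. Up to equivalence, a word in $S(3,j)$ has the form
\[
\bw=(a,b,\bp(v_0),x,\bp(v_1),\bp(v_2),y,\br),
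\]
where $a,b,v_i\in\cT$, $x\in\cH^+$, $y\in\cH^-$, and $\br$ contains $j$ pairs. After a small change of $b$, the letters $a,b$ generate a dense subgroup. By Lemma \ref{dense}(b), after a small change of $x$ we have $x=(u_1u_2)y^{-1}(u_1u_2)^{-1}$ with $u_1,u_2\in\cT$. By Lemma \ref{pairs}(b), after a further small change and an equivalence we have $v_1=u_1$ and $v_2=u_2$. Now
\[
(x,\bp(u_1),\bp(u_2),y)\sim(x,u_1,u_2,u_2^{-1},u_1^{-1},y)\sim(u_1,u_2,y^{-1},y,u',u'')
\]
for some $u',u''\in\cT$. We have gained the pair $(y^{-1},y)$, and we have kept $\bp(v_0)$ and $\br$.

Step 3: Alternating the first two steps shows that $S(3,4)$ is dense in $\cX$. Up to equivalence, a word in $S(3,4)$ consists of two letters $a,b\in\cT$ followed by seven pairs. Since $\bp(x)\sim\bp(x^{-1})$, we can arrange that the classes occur in the same order as in $(a,b,\bp(\tau),\bw_0)$. Perturb $b$ so that $a,b$ generate a dense subgroup, and apply Lemma \ref{pairs}(b) to all seven pairs. These perturbations stay inside $S(3,4)\subset\cX$.
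\end{proof}

\begin{proof}[Proof of Theorem \ref{precise}]
Let $U$ be a nonempty relatively open subset of $\cX$. We claim that $\overline{\pi(U)}$ has nonempty interior in $G$. By Proposition \ref{restore}, after applying a sequence of moves to $U$ we may assume that $U$ contains a word $(a,b,\bp(\tau),\bw_0)$. For $\bw$ close to $\bw_0$, the word $(a,b,\bp(\tau),\bw)$ belongs to $S(1,0)\subset\cX$, because it still contains $\bp(\tau)$. Hence it belongs to $U$. Thus $\pi(U)\supset ab\,\pi(\cN)$ for a neighbourhood $\cN$ of $\bw_0$, and the claim follows from Proposition \ref{local}.

Consequently the preimage in $\cX$ of a closed nowhere dense subset of $G$ is closed and nowhere dense. Since $\cX$ is a nonempty Polish space, $\pi(\cX)$ is not meager. The larger set $\Sigma=\pi(\cW)$ is a continuous image of a Polish space, so it has the Baire property \cite[Theorem 21.6]{Kec}. It is therefore comeager in some nonempty open set $V\subset G$. As $\Sigma$ is invariant under conjugation, it is comeager in $\bigcup_k\tau^{-k}V\tau^k$, and this set is dense by Corollary \ref{mix}(b). So $\Sigma$ is comeager in $G$.

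For any $F\in G$ the comeager sets $\Sigma$ and $F\Sigma^{-1}$ intersect, which means $F\in\Sigma\cdot\Sigma$. The classes can be reordered by moves.
\end{proof}

\section{Local density of the product map}\label{sec-local}

We now prove Proposition \ref{local}. For $p>0$ let $\gamma$ be the segment from $0$ to $pe_1$, and let
\[
T(z)=pe_1+\lambda(z-pe_1),\qquad C(h)=h^{-1}T^{-1}hT\quad(h\in G).
\]
The dependence on $p$ is omitted from the notation. Observe that $T(\gamma)\subset\gamma$.

\begin{defi}
A sequence $h_\nu\in G$ is \textbf{flat along $\gamma$} if it converges uniformly on a neighbourhood of $\gamma$ to a map $\Phi$ with $\Phi(z)=z+O(|z'|^3)$.
\end{defi}

It is essential in the next lemma that $V_0$ does not depend on $p$.

\begin{lemm}\label{transport}
For every neighbourhood $\cM$ of $\bv$ in $\cL^6$ there is a neighbourhood $V_0$ of the identity in $G$ with the following property. If $p>0$, the sequence $h_\nu$ is flat along $\gamma$, and $C(h_\nu)\in V_0$ for all $\nu$, then $C(h_\nu)\in\pi(\cM)$ for all large $\nu$.
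\end{lemm}

\begin{proof}
Step 1: An identity. For $E\in G$ and $P\in\Gamma$ put $E_j=P^{-j}EP^j$ and $\psi=E_0E_1\cdots E_{k-1}\in G$. Then $\psi E_k=EP^{-1}\psi P$, that is,
\begin{equation}\label{tele}
E=\cj{\psi}{E_k}\cdot\cj{\psi}{P^{-1}}\cdot P .
\end{equation}
Given $k\ge1$, let $J=\lceil p\lambda^{-k}\rceil$ and $c=p\lambda^{-k}/J$, so that $c\to1$ as $k\to\infty$. Put
\[
\iota_j=\Lambda^k\tau_c^{\,j}:\ z\mapsto\lambda^kz+\tfrac jJ\,pe_1\qquad(0\le j\le J).
\]
For $h\in G$ define the following elements of $G$, where the indices in the products increase from left to right:
\[
\psi=\prod_{j=0}^{k-1}\Lambda^{-j}C(h)\Lambda^j,\qquad
\phi=\prod_{j=0}^{J-1}\iota_j^{-1}C(h)\iota_j,\qquad
f=\iota_J^{-1}h\iota_J .
\]
Since $\iota_J^{-1}T\iota_J=\Lambda$, we have $\iota_J^{-1}C(h)\iota_J=f^{-1}\Lambda^{-1}f\Lambda$. Apply \eqref{tele} to $C(h)$ with $P=\Lambda$ and $k$ steps, and then to $\Lambda^{-k}C(h)\Lambda^k$ with $P=\tau_c$ and $J$ steps. This gives
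\begin{equation}\label{six}
C(h)=\cj{\psi\phi f^{-1}}{\Lambda^{-1}}\cdot\cj{\psi\phi}{\Lambda}\cdot\cj{\psi\phi}{\tau_c^{-1}}\cdot\cj{\psi}{\tau_c}\cdot\cj{\psi}{\Lambda^{-1}}\cdot\Lambda .
\end{equation}
The translation $\tau_c$ is the conjugate of $\tau$ by $\mathrm{diag}(c,c^{-1},1,\dots,1)\in G$. Hence there are $s>0$ and $0<\epsilon<1$, depending only on $\cM$, such that the word in \eqref{six} lies in $\cM$ whenever $|c-1|<\epsilon$ and $\psi,\phi,f$ are $\epsilon$-close to the identity on $B_s$. We set
\[
\delta=\tfrac12(1-\lambda^2)\epsilon,\qquad V_0=\{E\in G:\|E-\id\|_{B_{s+2}}<\delta\}.
\]

Step 2: Estimates. Let $h_\nu\to\Phi$ be as in the statement. The map $\Phi$ fixes $\gamma$ pointwise and has derivative $I$ there, so it is biholomorphic near $\gamma$, and $h_\nu^{-1}\to\Phi^{-1}$ near $\gamma$. Since $T(\gamma)\subset\gamma$, the maps $C(h_\nu)$ converge near $\gamma$ to
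\[
\Psi=\Phi^{-1}T^{-1}\Phi T,\qquad \Psi(z)=z+O(|z'|^3).
\]
By Vitali's theorem they also converge in the interior of $B_{s+2}$, to an extension of the germ of $\Psi$ at $0$, again denoted by $\Psi$. The Schwarz lemma gives $|\Psi(z)-z|\le\delta|z|^3/(s+2)^3$ there. So for every $k$,
\begin{equation}\label{est1}
\sum_{j=0}^{k-1}\|\Lambda^{-j}\Psi\Lambda^j-\id\|_{B_{s+1}}\le\delta\sum_{j\ge0}\lambda^{2j}<\epsilon .
\end{equation}
For large $k$, the balls $\iota_j(B_{s+1})$ lie in any given neighbourhood of $\gamma$, and $|z'|\le(s+1)\lambda^k$ on them. Hence $\iota_j^{-1}\Psi\iota_j-\id$ and $\iota_j^{-1}\Phi\iota_j-\id$ are $O(\lambda^{2k})$ on $B_{s+1}$, uniformly in $j$. As $J=O(\lambda^{-k})$, we can fix $k$ with $|c-1|<\epsilon$ and
\begin{equation}\label{est2}
\sum_{j=0}^{J-1}\|\iota_j^{-1}\Psi\iota_j-\id\|_{B_{s+1}}<\epsilon,\qquad\|\iota_J^{-1}\Phi\iota_J-\id\|_{B_s}<\epsilon .
\end{equation}
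For large $\nu$, the strict inequalities in \eqref{est1} and \eqref{est2} remain true with $C(h_\nu)$ and $h_\nu$ in place of $\Psi$ and $\Phi$. If maps $F_j$ satisfy $\sum_j\|F_j-\id\|_{B_{s+1}}<\epsilon<1$, then their composition is $\epsilon$-close to the identity on $B_s$. So for $h=h_\nu$ the word in \eqref{six} lies in $\cM$.
\end{proof}

The next lemma splits an automorphism into two factors to which Lemma \ref{transport} applies.

\begin{lemm}\label{split}
For every neighbourhood $V_1$ of the identity in $G$ there is a neighbourhood $V$ of the identity with the following property. For every $E\in V$ and every neighbourhood $V_2$ of the identity, there are $p>0$, $F\in EV_2$ and sequences $h_\nu,g_\nu\in V_1$, both flat along $\gamma$, such that
\[
F=h_\nu\,\sigma g_\nu^{-1}\sigma,\qquad T^{-1}h_\nu T\in V_2,\qquad T^{-1}g_\nu T\in V_2 .
\]
\end{lemm}

\begin{proof}
We may assume that $V_1=\{\|f-\id\|_{B_r}<\delta\}$ with $r>0$ and $0<\delta<1$. Put $B=B_{r+4}$. In Step 4 a constant $M$ will appear which depends only on $n$ and $r$. Fix $0<\eta<1/10$ with $(M+1)\eta<\delta$. By Lemma \ref{path} we can choose $V$ so that every $E\in V$ is the endpoint of an entire path $E_t$ with $|\partial_tE_t|<\eta$ on $[0,1]\times B_{r+6}$. Let such an $E$ be given, and assume, as we may, that $V_2=\{\|f-\id\|_{B_R}<\epsilon\}$ with $R\ge r+6$. Below, $t$ ranges over $[0,1]$ unless stated otherwise.

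Step 1: The path $F_t$. Let $D_1$ be the closed ball of radius $R+3$ about $T(0)=(1-\lambda)pe_1$, and put
\[
\ell_1=\C e_1,\quad\gamma_1=\gamma,\qquad \ell_2=\sigma(\ell_1),\quad\gamma_2=\sigma(\gamma),\quad D_2=\sigma(D_1).
\]
Thus $z_2=0$ on $\ell_1$ and $z_2=1$ on $\ell_2$. Let $K=B\cup D_1\cup D_2$, and let $K^{(j)}$ be its closed $j$-neighbourhood. We take $p$ so large that the three balls forming $K^{(2)}$ have disjoint projections to the $z_1$-axis, and that Corollary \ref{far} applies to the path $E_t$, the set $B_R$ and the two outer balls. Then $K$ is polynomially convex, and we obtain an entire path $F_t$ with
\begin{equation}\label{Ft}
F:=F_1\in EV_2,\qquad|\partial_tF_t|<\eta\ \text{ on }[0,1]\times K^{(2)}.
\end{equation}
These conditions persist if $F_t$ is replaced by $F_t+tb$ with $b\in\C^n$ small. The vectors $(x-F_t(y))/t$, with $x\in\gamma_1$, $y\in\gamma_2$ and $0<t\le1$, depend smoothly on three real parameters. Since $2n\ge4$, they form a set of measure zero. Choosing $b$ outside this set, we may assume
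\begin{equation}\label{disj}
\gamma_1\cap F_t(\gamma_2)=\emptyset\quad\text{for all }t\in[0,1].
\end{equation}
Let $Y_t$ be the velocity field of $F_t$. By \eqref{Ft} we have $|F_t-\id|<\eta$ on $K^{(2)}$, so $F_t(K^{(2)})\supset K^{(1)}$ by Brouwer's theorem. Together with the Cauchy estimates this yields
\begin{equation}\label{near}
|F_t^{-1}-\id|<\eta,\qquad|Y_t|<\eta,\qquad\|DF_t-I\|\le\eta\qquad\text{on }K^{(1)}.
\end{equation}

Step 2: A polynomially convex set. Put
\[
Z_t=K\cup\gamma_1\cup F_t(\gamma_2),\qquad Z=\{(t,z):t\in[0,1],\ z\in Z_t\}.
\]
By \eqref{near}, a point of $\gamma_2$ that $F_t$ maps into one of the three balls lies within $\eta$ of that ball. In particular $F_t(\gamma_2)$ misses $D_1$. With \eqref{disj} we conclude that
\begin{equation}\label{arms}
(D_1\cup\gamma_1)\cap(D_2\cup F_t(\gamma_2))=\emptyset .
\end{equation}
Points of $\gamma_2$ at depth at least $\eta$ in $B$ or $D_2$ stay in that ball under $F_t$. On each piece of $\gamma_2$ within $\eta$ of $\partial B$ or $\partial D_2$, the distance from the image point to the centre of the ball is strictly monotone. Indeed, $\gamma_2$ is nearly radial there and $\|DF_t-I\|\le\eta$. So $F_t(\gamma_2)$ meets each of $B$ and $D_2$ in a single subarc.

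It follows that $Z_t$ consists of three balls joined by arcs in the pattern of a tree. It is contractible, and hence polynomially convex by Theorem \ref{stolz}. The set $Z$ is polynomially convex as well. Its hull lies over $[0,1]$, and if a polynomial $f$ satisfies $|f(z_0)|>\|f\|_{Z_{t_0}}$, then $(1-(t-t_0)^2)^Nf(z)$ separates $(t_0,z_0)$ from $Z$ for large $N$.

Step 3: A holomorphic cutoff function. Consider the closed complex submanifolds
\[
L_1=\C\times\ell_1,\qquad L_2=\{(t,F_t(z)):t\in\C,\ z\in\ell_2\}
\]
of $\C^{1+n}$. By \eqref{near} they do not meet in $[0,1]\times B$. Let
\begin{align*}
A_1^0&=\{(t,z)\in L_1\cap Z: z\in B\cup D_1\cup\gamma_1\},\\
A_2^0&=\{(t,z)\in L_2\cap Z: z\in B\cup D_2\cup F_t(\gamma_2)\}.
\end{align*}
By \eqref{arms} these compact sets are disjoint. The rest of $L_1\cap Z$ is the set of its points with $z\in D_2\cup F_t(\gamma_2)$, and the rest of $L_2\cap Z$ is the set of its points with $z\in D_1\cup\gamma_1$. Both remainders are compact. So there are disjoint bounded open sets $N_i\supset A_i^0$ with $\overline{N_i}\cap L_i\cap Z=A_i^0$. By Step 2, $Z$ has a Stein neighbourhood $O$ which misses $L_1\cap\partial N_1$ and $L_2\cap\partial N_2$. Then $A_i=L_i\cap N_i\cap O$, $i=1,2$, are disjoint closed submanifolds of $O$ with $A_i\cap Z=A_i^0$.

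Define a holomorphic function $u^0$ near $[0,1]\times K$ by
\[
u^0(t,z)=\frac{z_2}{1+z_2-(F_t^{-1}(z))_2}\ \text{ near }B,\qquad u^0=0\ \text{ near }D_1,\qquad u^0=1\ \text{ near }D_2 .
\]
By \eqref{near} the denominator is within $\eta$ of $1$. Near $[0,1]\times K$ we have $u^0=0$ on $A_1$ and $u^0=1$ on $A_2$. By Theorem \ref{OW} there is $u\in\mathcal O(O)$ with
\[
u|_{A_1}=0,\qquad u|_{A_2}=1,
\]
which is as close to $u^0$ on $[0,1]\times K$ as we wish. In particular we may assume $|u|\le2(r+4)$ on $[0,1]\times B$.

Step 4: The flow. Fix a polynomial $Q$ in one variable such that $Q$ vanishes to order four at $0$ and $Q-1$ vanishes to order four at $1$. Let $\alpha_t$ be the potential of $Y_t$ from \eqref{pot}, and let $\Phi_t$ be the flow of
\[
\widetilde Y_t=X\bigl(Q(u(t,\cdot))\,\alpha_t\bigr).
\]
This field has the following properties.
\begin{itemize}
\item[(i)] We have $|\widetilde Y_t|\le M\eta$ on $B_{r+3}$, with $M=M(n,r)$. This follows from \eqref{pot}, \eqref{near}, the bound on $u$ and the Cauchy estimates.
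\item[(ii)] The field $\widetilde Y_t$ vanishes to order three along $A_1$, and $\widetilde Y_t-Y_t$ vanishes to order three along $A_2$.
\item[(iii)] On the balls of radius $R+2$ concentric with $D_1$ and $D_2$, the field $\widetilde Y_t$ tends uniformly to $0$ and to $Y_t$, respectively, as $u\to u^0$.
\end{itemize}
By (i), the trajectories starting in $B_{r+1}$ stay in $B_{r+2}$. By \eqref{near}, both $\Phi_1$ and $F^{-1}\Phi_1$ are within $(M+1)\eta<\delta$ of the identity on $B_{r+1}$, which contains $B_r\cup\sigma(B_r)$.

By (ii), $\Phi_t=\id$ on $\gamma_1$ and $\Phi_t=F_t$ on $\gamma_2$. Gronwall's inequality gives $\Phi_1(z)=z+O(|z'|^3)$ near $\gamma$. Near $\gamma_2$, the family $F_t^{-1}\Phi_t$ is the flow of the pullback $F_t^*(\widetilde Y_t-Y_t)$, which vanishes to order three along $\ell_2$. Hence also $\sigma F^{-1}\Phi_1\sigma(z)=z+O(|z'|^3)$ near $\gamma$.

By (iii), we can choose $u$ so that the trajectories starting in $T(B_R)$ and in $\sigma T(B_R)$ stay in $D_1$ and $D_2$, respectively, and
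\[
\|\Phi_1-\id\|_{T(B_R)}<\lambda\epsilon,\qquad\|F^{-1}\Phi_1-\id\|_{\sigma T(B_R)}<\lambda\epsilon .
\]

Thus the graphs of all trajectories starting in
\[
B_{r+1}\cup\gamma_1\cup\gamma_2\cup T(B_R)\cup\sigma T(B_R)
\]
lie in $Z$. Theorem \ref{AL} provides $h_\nu\in G$ converging to $\Phi_1$ uniformly on a neighbourhood of this set. Put $g_\nu=\sigma F^{-1}h_\nu\sigma$. After discarding finitely many terms, the sequences $h_\nu$ and $g_\nu$ have all the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
For a word $\bw=(x_1,\dots,x_6)$ put $\bw^*=(x_6^{-1},\dots,x_1^{-1})$. Then $\pi(\bw^*)=\pi(\bw)^{-1}$ and $\bv^*=\bv$. So there is a neighbourhood $\cM$ of $\bv$ such that $(\bw_1^*,\cj{\sigma}{\bw_2})\in\cN$ for all $\bw_1,\bw_2\in\cM$. Take $V_0$ from Lemma \ref{transport}, a neighbourhood $V_1$ of the identity with $V_1^{-1}V_1\subset V_0$, and $V$ from Lemma \ref{split}. We show that $V\subset\overline{\pi(\cN)}$.

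Let $E\in V$, let $V_2\subset V_1$ be any neighbourhood of the identity, and apply Lemma \ref{split}. Then $C(h_\nu)$ and $C(g_\nu)$ lie in $V_1^{-1}V_2\subset V_0$. By Lemma \ref{transport} they lie in $\pi(\cM)$ for large $\nu$. Therefore $\pi(\cN)$ contains
\[
C(h_\nu)^{-1}\,\sigma C(g_\nu)\sigma=(T^{-1}h_\nu T)^{-1}\cdot F\cdot\sigma(T^{-1}g_\nu T)\sigma\ \in\ V_2^{-1}\,E\,V_2\,\sigma V_2\sigma .
\]
As $V_2$ shrinks, these elements converge to $E$.
\end{proof}

\section{The number of factors}\label{sec-count}

\begin{proof}[Proof of Theorem \ref{main}]
With $b=1/(1-\lambda)$ we have $\tau=(\tau_b\Lambda\tau_b^{-1})\Lambda^{-1}$. So every element of $\cT$ is the product of an element of $\cH^+$ and an element of $\cH^-$. By Theorem \ref{precise}, every $F\in G$ is then a product of $24$ elements of $\cH^+$ and $24$ elements of $\cH^-$, and Hurwitz moves make the two classes alternate. If $F\in\widehat G$, write $F^*\omega=\mu^q\omega$ with $\mu\in\C^*$. Then $\mu^{-1}F\in G$, which accounts for one more factor.
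\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The quotient $\widehat G/G\cong\C^*$ is abelian, so all commutators lie in $G$. Conversely, group the $32$ factors in Theorem \ref{precise} into $16$ products $xy$, where either $x,y\in\cT$, or $x\in\cH^+$ and $y\in\cH^-$. In both cases $y=gx^{-1}g^{-1}$ for some $g\in G$, so $xy$ is a commutator.

The translation $\tau$ and the map $z\mapsto\mu z$ are the time-one maps of the complete fields $\partial/\partial z_1$ and $(\log\mu)\sum_jz_j\,\partial/\partial z_j$. These fields, and their images under elements of $G$, satisfy $L_X\omega\in\C\omega$. The $32$ factors together with one scalar factor give the second assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{poly}]
The polynomial automorphism group of $\C^2$ is acylindrically hyperbolic \cite{MO}. Such a group carries a homogeneous quasimorphism $\varphi$ which is not a homomorphism \cite{BF}. Recall that $\varphi$ is invariant under conjugation and additive on commuting elements. It vanishes on $\mathrm{SL}_2(\C)$, in which every element is a bounded product of commutators. So its restriction to $\mathrm{GL}_2(\C)$ is $\chi\circ\det$ for a homomorphism $\chi:\C^*\to\mathbb R$.

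Then $\varphi_0=\varphi-\chi\circ\mathrm{Jac}$ is a nonzero homogeneous quasimorphism vanishing on all polynomially linearizable automorphisms. It is bounded on products of $N$ of them. On the other hand $\varphi_0$ is unbounded, and it remains so on the automorphisms with Jacobian one, since every automorphism differs from one of these by a linear factor.
\end{proof}

\begin{rema}
We do not claim that the numbers $48$ and $16$ are optimal. The contraction $\Lambda$ is needed in Lemma \ref{transport}, where it shrinks a fixed ball into a thin neighbourhood of $\gamma$. Our argument does not decide whether $G$ itself is perfect, or whether it is generated by $\cT$ alone.
\end{rema}

\end{document}
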